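\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{rk}{Remark}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title{Structural stability of surface endomorphisms with critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A transversality condition is shown to be necessary and sufficient for the $C^\infty$ structural stability of an Axiom A endomorphism of a closed surface. Critical points and basic pieces of saddle type are both allowed. This solves a problem of P.~Berger. The condition is also sufficient for holomorphic endomorphisms of $\PP^2(\mathbb C)$, and it is verified by examples of every degree $d\ge2$. Each of these examples is conjugate, on the whole projective plane, to all its holomorphic perturbations.
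\end{abstract}

\maketitle

\section{Introduction}

A map $f:M\to M$ is structurally stable in a given class if every nearby map of the class is conjugate to $f$ by a homeomorphism of $M$. We do not ask this homeomorphism to be close to the identity. For $C^1$ diffeomorphisms, stability was characterized by J.~Robbin, C.~Robinson and R.~Ma\~n\'e (\cite{rb}, \cite{rs}, \cite{ma}). For noninvertible maps, F.~Przytycki found necessary conditions \cite{prz}. J.~Iglesias, A.~Portela and A.~Rovella then characterized the $C^1$ stable endomorphisms of surfaces \cite{ipr}.

A $C^1$ stable map has no critical points, so all this leaves out most smooth maps. In the $C^\infty$ topology critical points can be stable. We use the following weak form of Axiom A, taken from \cite{br}. It assumes neither injectivity on the basic pieces nor the absence of critical points in them.

\begin{defi}
A map $f$ satisfies Axiom A if the periodic points are dense in the nonwandering set $\Omega$, and there is a continuous subbundle $E^s$ of $T_\Omega M$ such that $Df$ maps $E^s$ into itself, contracts it uniformly, and expands $T_\Omega M/E^s$ uniformly.
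\end{defi}

Stable surface maps with critical points were constructed in \cite{ipr1}. The most general sufficient condition we know is due to P.~Berger \cite{be1}. It requires $\Omega$ to be the union of an expanding set and a hyperbolic attractor, so it excludes saddles. Saddles and critical points are both allowed in the theorem of P.~Berger and A.~Kocsard \cite{bk}, but there only the inverse limits are conjugate. In \cite{be2}, Berger poses the problem of describing the structurally stable maps among the Axiom A surface endomorphisms that have critical points. We give this description.

The condition involved is Definition \ref{stc} below. Roughly, it says that the images of the critical curves, the unstable manifolds and the stable manifolds are all in general position.

\begin{thm}\label{real}
A $C^\infty$ Axiom A endomorphism $f$ of a closed surface is $C^\infty$ structurally stable if and only if:
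\begin{enumerate}
\item every critical point of $f$ is a fold or a cusp, and
\item $f$ satisfies the Strong Transversality Condition.
\end{enumerate}
\end{thm}

The proof of sufficiency also works over $\mathbb C$. Structural stability is dense among rational maps of the sphere \cite{mss}, and it holds for hyperbolic polynomial automorphisms of $\mathbb C^2$ \cite{bj}. For endomorphisms of $\PP^2=\PP^2(\mathbb C)$, the available results concern hyperbolic sets \cite{jo} or the support of the equilibrium measure \cite{bbd}. We know of no earlier example of degree at least two that is stable on the whole space.

\begin{thm}\label{complex}
A holomorphic Axiom A endomorphism of $\PP^2$ that satisfies (1) and (2) is structurally stable among holomorphic endomorphisms. Such maps exist in every degree $d\geq2$.
\end{thm}

The main idea comes from \cite{ipr}. Unstable manifolds that reach a point through different preorbits must be in general position. They then meet only in the basins of the sinks, and the conjugacy can be built on a fundamental domain of these basins by intersecting two families of leaves. Here the images of the critical curve are treated as further unstable leaves, with a finite past. A leaf that passes through a fold is intersected with its own reflection.

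Other ingredients are classical. We obtain the conjugacy by integrating a vector field, as is usual in singularity theory. An invariant plane field, built as in \cite{hps}, replaces the unstable foliations of \cite{dm} and \cite{ipr}. The examples imitate the construction of Smale and Shub, who compose a given map with a gradient flow (see \cite{sh}).

\section{Definitions}

Either $M$ is a closed surface and maps are $C^\infty$, or $M=\PP^2$ and maps are holomorphic. In the second case lines, curves and dimensions in $M$ are complex.

{\em Critical points.} Let $C=C(f)$ be the critical set. A critical point is a fold if, in suitable coordinates in the source and in the target, the map is $(u,v)\mapsto(u,w)=(u,v^2)$. We then write $\iota(u,v)=(u,-v)$. It is a cusp if the map is $(u,v)\mapsto(u,v^3+uv)$. A {\em Whitney map} has no other critical points.

Whitney maps form an open set, which is dense in the real case. The normal forms persist under perturbation, with coordinates that depend smoothly on parameters (see \cite{gg}). In particular $C$ is a smooth curve, and near each of its points every map $g$ close to $f$ is injective on $C(g)$.

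{\em Hyperbolicity.} We use the following standard facts about an Axiom A map (\cite{ru}, \cite{jo}, \cite{br}).

\noindent{\bf (H1)} $\Omega$ is a finite union of basic pieces. The codimension of $E^s$ is constant on each piece, and we call it the index. A piece is a sink (an attracting cycle), a saddle piece or an expanding piece according as its index is $0$, $1$ or $2$. Every forward orbit and every infinite preorbit is asymptotic to one contained in a basic piece. Periodic orbits are dense among the full orbits in $\Omega$.

\noindent{\bf (H2)} The full orbits in $\Omega$ have distinct hyperbolic continuations for nearby maps. Their local stable and unstable manifolds depend continuously on the orbit, in every $C^r$ topology, and smoothly on parameters. Suppose the map varies with velocity $\xi$. The normal velocity of a local unstable manifold, at a point with preorbit $(x_{-n})$, is at most a constant times $\sum_{n\ge1}\lambda^n|\xi(x_{-n})|$, where $\lambda<1$. For a local stable manifold the same holds with $\sum_{n\ge0}\lambda^n|\xi(f^nx)|$. In an expanding piece, local stable manifolds are points.

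For $z\in M$ let $\ind(z)$ be the index of the piece that attracts $z$. Let $E^s(z)$ be the space of vectors at $z$ whose iterates tend to zero.

\begin{defi}
Let $f$ be an Axiom A Whitney map. A {\em past} of $z$ is a preorbit of $z$ of one of the following kinds.
\begin{enumerate}
\item A finite preorbit $z_{-n},\dots,z_0=z$ with $n\ge1$ and $z_{-n}\in C$. Its weight is $1$ if $z_{-n}$ is a fold and $2$ if it is a cusp.
\item An infinite preorbit that converges to a saddle piece, of weight $1$, or to a sink, of weight $2$.
\end{enumerate}
The {\em future} of $z$ is its forward orbit, and has weight $\ind(z)$. Two pasts are {\em nested} if one extends the other.
\end{defi}

A past $\alpha$ of weight one defines a germ $\gamma_\alpha$ of parametrized curve through $z$. It is the image under $f^n$ of the germ at $z_{-n}$ of $C$, or of the local unstable manifold of the preorbit. The only preorbit that converges to a sink is the periodic one.

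\begin{defi}\label{stc}
The map $f$ satisfies the Strong Transversality Condition if the following hold at every $z\in M$.

\noindent{\bf (T1)} The weights of the future and of all the pasts of $z$ add up to at most $2$.

\noindent{\bf (T2)} If $\alpha,\beta$ are pasts of $z$ that are not nested, then $\gamma_\alpha$ and $\gamma_\beta$ are transverse.

\noindent{\bf (T3)} If $z\in C$ has a past $\alpha$, then $\gamma_\alpha$ is transverse to $C$ and to $\ker Df_z$.

\noindent{\bf (T4)} If $\ind(z)=1$ and $z$ has a past $\alpha$, then $\gamma_\alpha$ is transverse to $E^s(z)$.
\end{defi}

\begin{rk}\label{obs}
Assume (T1). Then the pasts in (T2)--(T4) have weight one, and contain no critical point between their beginning and $z$. So their curves are immersed. In (T3) the point $z$ is a fold, and the condition says that $\gamma_\alpha$ is transverse to $\iota\gamma_\alpha$. Moreover a point of $\Omega$ has no pasts outside its own basic piece, $C\cap\Omega=\emptyset$, and $f$ is injective on the saddle pieces.
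\end{rk}

\section{Necessary conditions}

In this section $M$ is a real surface and $f$ is a stable Axiom A map. Let $\U$ be an open neighborhood of $f$ where (H2) applies and all maps are conjugate to $f$. For each $k$, the maps of $\U$ have the same finite number of points of period $k$. Hence their periodic orbits are all continuations of those of $f$. They are hyperbolic, and conjugacies preserve their indices.

\begin{lemma}
Every $g\in\U$ is a Whitney map.
\end{lemma}

\begin{proof}
By density, every map of $\U$ is conjugate to a Whitney map. Suppose that $x\in C(g)$ is neither a fold nor a cusp.

If $Dg_x=0$, perturb $g$ so that its quadratic part is linearly equivalent to $(u^2-v^2,2uv)$ or to $(u^2,v^2)$. In the first case $x$ is an isolated point of the set where $g$ is not locally injective. In the second, some points have four preimages arbitrarily close to $x$. Neither happens for a Whitney map.

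Otherwise write $g=(u,\varphi(u,v))$ with $x=(0,0)$. The cusps are the nondegenerate zeros of $(\varphi_v,\varphi_{vv})$, and $x$ is a degenerate zero. After adding a small polynomial to $\varphi$, one of the following holds at $x$:
\begin{itemize}
\item[(a)] $\varphi_{vvv}=0$ and $\varphi_{uv}\varphi_{vvvv}\ne0$;
\item[(b)] $\varphi_{uv}=0$, $\varphi_{vvv}\neq0$, and $\varphi_v$ has a nondegenerate Hessian.
\end{itemize}
Then $x$ is an isolated zero. A perturbation that vanishes near $x$ makes all the other critical points folds or cusps. Now add to $\varphi$, near $x$, the term $sv^2$ in case (a) and $sv$ in case (b). For small $s\neq0$ this gives a Whitney map. It has two cusps near $x$ for one sign of $s$ and none for the other, while the number of cusps elsewhere is constant.

But conjugacies between Whitney maps preserve critical points, which are the points of local noninjectivity. They also preserve cusps, which are the critical points where the map is open. This is a contradiction.
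\end{proof}

Call a past {\em elementary} if it is finite or converges to a periodic orbit. Call a future elementary if it converges to a periodic orbit. These notions and their weights make sense for every $g\in\U$, and conjugacies preserve them. A {\em configuration} consists of a point $z$, finitely many of its pasts, and possibly its future. We require these to be elementary unless $g=f$. Let $m$ be the sum of their weights.

Assume that no periodic point of $g$ is critical. We describe a configuration by equations. If the future is used, replace $z$ by an iterate that lies on a local stable manifold.

Suppose that $z$ is now periodic. Its future and its periodic preorbit (when this is a past) have total weight $2$, and they cannot violate Definition \ref{stc} by themselves. So we only consider the configurations made of them and one more past. Moving $z$ along its cycle, we may assume that the point $z_{-1}$ of this past is not periodic. The periodic preorbit is left out of the tree below.

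Cut each infinite past at a remote point, its {\em tip}, lying on a local unstable manifold. We obtain a finite tree with root $z$. A repetition among the iterated preimages of a point forces that point to be periodic. Hence the vertices are distinct, none lies strictly before a tip on its past, and only the root lies on the forward orbit of $z$.

Regard the vertices as unknowns, subject to these equations:
\begin{itemize}
\item two equations $g(x)=x'$ for each edge;
\item one equation for a fold, and two for a cusp, on the $2$-jet of $g$ at the first vertex of each finite past;
\item one equation placing each tip on its local unstable manifold;
\item if $z$ is periodic, two equations saying that the root is the continuation of $z$; otherwise, if the future is used, $\ind(z)$ equations placing the root on its local stable manifold.
\end{itemize}
With $k$ vertices there are $2k$ unknowns and $2k-2+m$ equations.

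\begin{lemma}\label{sub}
There is a smooth finite dimensional family through $g$ for which this system, as a function of the parameter and the vertices, is a submersion at the given solution.
\end{lemma}

\begin{proof}
Near each vertex other than the root, add to $g$ an arbitrary small polynomial of degree two, cut off outside a disc of radius $r$.

Suppose first that the invariant manifolds do not move. Then the linearized system is onto. Indeed, moving the tips and the root solves their equations, the derivatives of the polynomials solve the fold and cusp equations, and their constant terms solve the edge equations.

The invariant manifolds may move, because the orbits that define them may visit the discs. These orbits contain no center of a disc, so the time of the first visit tends to infinity as $r\to0$. The velocities of the perturbations remain bounded in $C^0$. By (H2), the resulting terms of the linearized system tend to zero. So the system is onto for small $r$.
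\end{proof}

\begin{lemma}\label{ks}
For $g$ in a residual subset of $\U$, conditions (T1)--(T4) hold for elementary pasts and futures.
\end{lemma}

\begin{proof}
By multijet transversality, a generic map has no periodic critical point. Consider an elementary configuration of such a map. The submersion property of Lemma \ref{sub} persists for nearby maps and vertices. By Sard's theorem, for an open and dense set of nearby maps all the solutions in a fixed compact neighborhood of the vertices are regular. Countably many such neighborhoods cover all pairs formed by a map and a configuration.

So for a generic map all solutions are regular. Thus $m\le2$, which is (T1). For $m=2$, regularity is (T2), (T4), or the transversality to $C$ in (T3).

Tangency to the kernel in (T3) is one more equation. For an elementary configuration, the discs can be taken disjoint from the orbits that define the invariant manifolds. Changing the $1$-jet at the fold then rotates the kernel without changing the incoming curve. So the enlarged system is also a submersion, and generically it has no solution.
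\end{proof}

Say that two arcs {\em cross} at a pair of parameters if they have there an isolated intersection with nonzero intersection number. Crossings are preserved by homeomorphisms, and persist under $C^0$ perturbations of the arcs. The arcs defined by elementary data are preserved by conjugacies. So Lemma \ref{ks} gives, for {\em every} $g\in\U$:

\noindent{\bf (E1)} Every elementary configuration has weight at most $2$.

\noindent{\bf (E2)} For elementary data, $\gamma_\alpha$ crosses $\gamma_\beta$ in the situation of (T2), crosses $C$ in that of (T3), and crosses the stable curve through $z$ in that of (T4).

\medskip\noindent
{\em Proof of (T1).}
A periodic critical point has infinitely many finite pasts, so by (E1) there is none. If (T1) fails, $f$ has a configuration with $m\ge3$. Fix the family given by Lemma \ref{sub}.

Replace the orbits of $\Omega$ that define the invariant manifolds by nearby periodic orbits. This changes the system by an arbitrarily small amount in $C^0$. A zero of a submersion survives such a change, by degree theory. We get a map of $\U$ with an elementary configuration of weight $m$. Its pasts are distinct because its vertices are. This contradicts (E1).

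\medskip\noindent
{\em Proof of (T2), (T4) and the first half of (T3).}
Suppose that one of them fails at $z$ for a past $\alpha$. In the case of (T2), take $z$ to be the point where $\alpha$ and $\beta$ merge. By Remark \ref{obs} and hyperbolicity, $z\notin\Omega$. Hence the point $z_{-1}$ of $\alpha$ is wandering, and a small disc around it misses all the other orbit points involved.

Perturbing in this disc, we can replace $\gamma_\alpha$ by its image under any diffeomorphism close to the identity. This changes neither the second curve nor the map near $z$. It also does not change the local invariant manifolds of small size of $\Omega$.

First make the tangency quadratic. Next replace the data by elementary ones, which changes the curves slightly in $C^2$. Finally translate $\gamma_\alpha$ to restore a quadratic tangency. This is not a crossing, which contradicts (E2).

\medskip\noindent
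{\em Proof of the second half of (T3).}
Suppose that $\gamma_\alpha$ is tangent to the kernel at a fold $z$. In fold coordinates it is a graph $u=\varphi(v)$ with $\varphi'(0)=0$. Perturbing as above, we get $g_0\in\U$ for which $\alpha$ is elementary, $\varphi'(0)=0$ and $\varphi'''(0)\ne0$. Let $g_s$ be a perturbation that adds $sv$ to $\varphi$. For small $s$ with $s\varphi'''(0)<0$, the curve $g_s\circ\gamma_\alpha$ has a double point with parameters $\pm v_s\neq0$, and $v_s\to0$ as $s\to0$. We contradict this by counting double points.

If $\alpha$ is finite of length $n$, let $\nu(g)$ be the number of pairs of distinct points of $C(g)$ with the same image under $g^{n+1}$.

Suppose that $\alpha$ converges to a saddle of period $k$. View the unstable branches of the saddles of period $k$ as half lines in the inverse limit, with projection $\pi$ to $M$ and shift $\hat g$. For each branch $b$ whose projection meets $C(g)$, let $x_b$ be its first point over $C(g)$. Let $b_n$ be the open arc from the saddle to $\hat g^{2kn}(x_b)$. Fix $n$ so large that, for $g_0$, one of these arcs contains $\alpha$. Let $\nu(g)$ be the sum over $b$ of the number of double points of $g\circ\pi$ on $b_n$.

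In both cases $\nu$ is a conjugacy invariant. For a map as in Lemma \ref{ks}, the curves in question are locally injective and have transverse double points, including on the closed arcs. So $\nu$ is finite and constant on $\U$.

By (E2) all the double points of $g_0$ are crossings, so they persist for $g_s$. In the second case they also remain in the arcs $b_n$. Indeed, a branch that meets $C$ continues to do so by (E2), and a compact arc that avoids $C$ continues to avoid it. The new double point is different from these, since its two parameters are arbitrarily close. Therefore $\nu(g_s)>\nu(g_0)$, a contradiction.

This proves the necessity in Theorem \ref{real}.

\section{Example}

In $\PP^2$ let $L=\{x_2=0\}$, $L'=\{x_0=0\}$, $e_0=[1:0:0]$ and $e_2=[0:0:1]$. Let $G$ be an endomorphism of degree $d\ge2$, and put $V=G(C(G))$ and $D=G(L)$. Assume:
\begin{itemize}
\item[(G1)] $G$ is a Whitney map. A point of $V$ has either one critical preimage, or two, which are folds with transverse images.
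\item[(G2)] $G|_L$ is an immersion whose multiple points are nodes outside $V$. The line $L$ avoids $G^{-1}(\operatorname{Sing}V)$ and is transverse to the reduced curve $G^{-1}(V)$.
\item[(G3)] $q=G(e_0)$ is a smooth point of $D$ outside $V$.
\item[(G4)] $L'$ avoids $q$ and meets $D\cup V$ transversally at smooth points, and $e_2\notin D\cup V$.
\end{itemize}

A general $G$ satisfies these conditions. By \cite[Theorem 1.1]{cf}, a general projection to $\PP^2$ of a smooth projective surface has a smooth ramification curve. Its branch curve has only nodes and cusps, which come respectively from two simple ramification points and from one double ramification point. Apply this to the $d$-th Veronese surface. A simple ramification point is a fold. A double one has the form $(u,v^3+a(u)v)$, and smoothness of the ramification curve gives $a'(0)\ne0$. This is (G1).

For general $G$, the restriction $G|_L$ is a general rational plane curve of degree $d$, so it is a nodal immersion. The rest of (G2) holds for every $G$ and a general line. For the nodes, note that the pairs $x\ne x'$ with $G(x)=G(x')\in V$ span at most a one dimensional family of lines. So (G2) holds for a general pair $(G,L)$. Composing $G$ on both sides with general projective transformations gives (G2)--(G4) for our fixed lines and points.

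\begin{prop}\label{ex}
Let $A[x_0:x_1:x_2]=[x_0:\delta x_1:\delta^2x_2]$. For small $\delta>0$, the map $f=G\circ A$ is an Axiom A Whitney map and satisfies the Strong Transversality Condition.
\end{prop}

\begin{proof}
Choose small neighborhoods $Q$ of $q$, $W$ of the finite set $\operatorname{Sing}(D\cup V)$, and $N$ of $L'\cap(D\cup V)$. Take their closures disjoint, with $\bar Q\cap V=\emptyset$ and $(\bar Q\cup \bar W)\cap L'=\emptyset$.

Let $U$ be a thin neighborhood of $D\cup V$ with $e_2\notin\bar U$ and $\bar U\cap L'\subset N$. Let $T$ be a thin neighborhood of $L$ with $G(\bar T)\subset U$. We can arrange that

\noindent$(*)$ a point outside $W$ has at most one $G$-preimage in $T\cup C(G)$, and this preimage is neither a cusp nor a point of $T\cap C(G)$.

As $\delta\to0$, compact sets that avoid $L'$ are contracted by $A$ to $e_0$, and compact sets that avoid $e_2$ are pushed to $L$. So for small $\delta$,
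$$A(\bar U)\subset T,\qquad f(\bar U)\subset U,\qquad f\big((\bar U\setminus N)\cup\bar W\cup\bar Q\big)\subset Q .$$
Moreover $f$ contracts $Q$ to a fixed point $p$.

{\bf (1) Axiom A.} Let $K$ be the set of points whose orbit never enters $U$. It lies in a small neighborhood of $e_2$. Hence $A(K)$ lies in a fixed compact set that avoids $L$ and $C(G)$. In the chart $x_2=1$ the map $A$ is $\operatorname{diag}(\delta^{-2},\delta^{-1})$, so $K$ is expanding.

In $N$ use the coordinates $(\xi,\eta)=(x_0/x_1,x_2/x_1)$, in which $A(\xi,\eta)=(\xi/\delta,\delta\eta)$. By (G4), a cone $|d\eta|\le\kappa|d\xi|$ contains in its interior the directions tangent to $D\cup V$ in $N$.

Let $x\in U\cap N$ with $f(x)\notin Q$. Then $A(x)$ is close to $L$ and stays in a fixed compact part of the chart. The map $A$ expands the cone at $x$ by $1/\delta$ and sends it to directions of slope $O(\delta^2)$. If $f(x)\in N$, then $G$ is regular at $A(x)$ and sends these directions back into the cone. The Jacobian of $f$ at such points is bounded independently of $\delta$. So the maximal invariant set $\Lambda$ of $U\cap N$ is hyperbolic of index one.

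The chain recurrent set is contained in $K\cup\Lambda\cup\{p\}$, so it is hyperbolic. By shadowing, the periodic points are dense in it. This gives Axiom A.

{\bf (2) Transversality.} The critical values of $f$ form the curve $V\subset U$. So all the points that have a past lie in $U$. In particular none has index two. In a past of $z$, the point $z_{-1}$ is critical or lies in $U$, so $A(z_{-1})\in C(G)\cup T$.

A past of a point of $N$ stays in $N$, except for its initial critical point. By $(*)$ there is at most one such past, and it has weight one. Its curve is tangent to the cone, since the cone is invariant and contains the directions of $V$. A point of index one that has a past lies in $N$, together with its future. So (T1) and (T4) hold at such points.

The remaining points with a past have index zero. If $z\notin Q$, the preimages of $z$ in $U$ lie in $N$. Thus $z$ has at most one past, of weight one, unless $z\in W$.

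Let $z\in W$. Each preimage of $z$ in $U$ has at most one past, and $A$ makes its curve almost parallel to $L$ at a point close to $L$. So the curves at $z$ are arranged as a small perturbation of the branches of $G|_L$ and $G|_{C(G)}$ at a singular point of $D\cup V$. Conditions (G1) and (G2) then give (T1) and (T2) at $z$, and (T3) at its critical preimages. By $(*)$, every critical point that has a past is such a preimage.

Finally, a point of $Q$ has no critical preimage, and at most one preimage in $U$. Its pasts just extend those of that preimage. Going backwards, we either leave $Q$ and reach a case already treated, or stay in $Q$ forever. The latter occurs only for $p$, whose only past is the periodic one.
\end{proof}

\section{Sufficient conditions}

Now $f$ is a real or holomorphic Axiom A Whitney map that satisfies the Strong Transversality Condition. We join $f$ to a nearby map by a path $f_t$, and look for a vector field on $[0,1]\times M$ that is invariant under $(t,x)\mapsto(t,f_t(x))$. The field will be continuous but not Lipschitz in general, so uniqueness of its integral curves is proved separately.

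\subsection{Controlling the pasts}

Let $B$, $S$ and $K$ be the sets of points of index $0$, $1$ and $2$. Let $\A$ be the set of points that have an infinite past, and let $\Lambda=\A\setminus B$.

\begin{lemma}
The set $K$ is compact, expanding, and disjoint from $C$. The set $\A$ is a compact attractor with basin $M\setminus K$. The set $\Lambda$ is compact and hyperbolic of index one, it is disjoint from $C$, and $f|_\Lambda$ is bijective.
\end{lemma}

\begin{proof}
By (T1), no orbit goes from a nonexpanding piece to an expanding one, and no orbit leaves a sink. So a cycle of basic pieces would involve only expanding pieces or only saddle pieces. Its connecting orbits contain no critical points by (T1), and in the saddle case they are transverse by (T4). By shadowing they would be accumulated by periodic points, and so would lie in $\Omega$. Hence there are no cycles.

The usual construction of filtrations (see \cite[Proposition 1.1]{prz}) now shows that $\A$ is a compact attractor with basin $M\setminus K$. Thus $K$ is compact, and by (T1) it contains no critical points. Each of its orbits converges to an expanding piece, so it is expanding by compactness.

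By (T1), each point of $\Lambda$ has exactly one past. Hence $f|_\Lambda$ is bijective and $\Lambda\cap C=\emptyset$. By (T4), no nonzero vector has a bounded full orbit over $\Lambda$. All the minimal subsets of $\Lambda$ have index one. These two properties imply hyperbolicity, by the theorem of Sacker and Sell \cite{ss}.
\end{proof}

Call an open set $U$ trapping if $f(\bar U)\subset U$. There are arbitrarily small trapping neighborhoods $U$ of $\A$, and $B$ is exhausted by trapping sets $U_0$ with $\bar U_0\subset B$. The {\em blocks} $U\setminus\bar U_0$ form a basis of neighborhoods of $\Lambda$. An orbit that leaves a block never comes back to it, and the same holds for nearby maps.

Near $\Lambda$ fix a smooth splitting $TM=E_1\oplus E_2$, close to the hyperbolic one, and an adapted metric. The cone $|v_2|\le|v_1|$ is then strictly invariant and expanded.

For $g$ near $f$, define the infinite pasts as the preorbits contained in $U$. Apart from the periodic preorbits of the sinks, they eventually lie in the block. So they have local unstable curves, and we give them weight one. Let $P(g)$ be the set of points that have a past.

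There is $n_0$ such that $g^{n_0}(C(g))\subset U$ for all $g$ near $f$. This implies the following {\em limit principle}. If $g_k\to g$ and $z_k\to z$, then any sequence of pasts of $z_k$ has a subsequence that converges to a past of $z$. The limit is finite if the lengths are bounded, and infinite otherwise.

\begin{lemma}\label{open}
There are a block $N_0$, a neighborhood $Q$ of the sinks and a neighborhood $\U$ of $f$ such that every $g\in\U$ is a Whitney map with these properties.
\begin{enumerate}
\item $g$ is a diffeomorphism of each of $N_0$ and $Q$ onto its image, and contracts $\bar Q$ into $Q$. If $x\in N_0\cup Q$, no preimage of $g(x)$ other than $x$ lies in $P(g)\cup C(g)$.
\item A point of $N_0$ has at most one past. This past has weight one, and its curve is tangent to the cone.
\item Conditions (T1) and (T2) hold at the points of $Q$, and (T3) holds along their pasts.
\end{enumerate}
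\end{lemma}

\begin{proof}
(1) For $g=f$ and $x$ in $\Lambda$ or in a sink, this follows from (T1). It extends to neighborhoods by compactness and the limit principle.

(2) Let $J(g)$ consist of the images of the cusps, the images of the points of $P(g)\cap C(g)$, and the points with two preimages in $P(g)\cup C(g)$. A point with two pasts, or with a past starting at a cusp, lies on the forward orbit of $J(g)$.

If $g_k\to f$, every limit of points of $J(g_k)$ lies in $J(f)$. The only case to check is that of two preimages tending to the same point $x$. Then $x$ is critical. Since $g_k$ is injective on $C(g_k)$ near $x$, one of the two preimages lies in $P(g_k)$. So $x\in P(f)\cap C(f)$.

Thus $J(f)$ is compact, and it lies in $B$ by (T1). If $U_0$ is large, then $J(g)\subset U_0$ for $g$ near $f$. This gives uniqueness and weight one in the block.

For the cone, let $g_k\to f$ and let $z_k\in P(g_k)$ tend to a point of $\Lambda$. Infinite pasts are tangent to the cone. Suppose the pasts are finite and start at $c_k\to c$. Their lengths tend to infinity, and $c\in S$. By (T4), after a fixed number of iterates the curve issued from $c$ lies near $\Lambda$ and is tangent to the interior of the cone. The same holds for $c_k$ with $k$ large, and the curve stays in the cone until it reaches $z_k$. So the assertion holds in a small enough block.

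(3) By (1), for $x\in Q$ the pasts of $g(x)$ are the extensions of those of $x$. So it is enough to work near a point $z$ of a compact fundamental domain in $Q$. By the limit principle, for $(g,y)$ near $(f,z)$ each past of $y$ is close to a past $\alpha$ of $z$. If $\alpha$ is infinite, this means that it follows $\alpha$ for a long time, far back into $N_0$.

Suppose that $\alpha$ contains no critical point other than its first one. Then at most one past of $y$ is close to $\alpha$, by (2) or by the local injectivity of $g$ on $C(g)$. Its weight is at most that of $\alpha$. When $\alpha$ has weight one, the two curves have close directions; for infinite $\alpha$ this follows from (2) and the contraction of the cone. So (T1) and (T2) persist.

Otherwise $z$ has two nested pasts, and $\alpha$ passes through a fold $c$. The preimages of $y$ near $c$, if there are any, are a single fold or two regular points $x,\iota x$. Each of them has at most one past, with direction close to that of $\alpha$ at $c$. Since this direction is transverse to its reflection, (T1)--(T3) hold.
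\end{proof}

Fix blocks $N=U\setminus\bar U_0$ and $N'=U'\setminus\bar U_0$ with $\bar U\subset U'$ and $\bar N'\subset N_0$, and shrink $\U$ accordingly. Every map close enough to $f$ is the end $f_1$ of a smooth path $f_t$ in $\U$, $t\in I=[0,1]$, with $f_0=f$. Put
$$F(t,x)=(t,f_t(x)).$$

From now on $B,S,K,\A,P,C$ denote the corresponding subsets of $I\times M$. Here $B$ is the basin of the sinks, $S$ is the set of points whose orbit eventually stays in $N$, and $K$ is the set of points whose orbit never enters $U$. For small $\U$, the set $K$ is uniformly expanding in the fibers. We write $N$ for $I\times N$, and similarly for $N'$, $N_0$, $Q$, $U$ and $U_0$.

As $t$ varies, the curve of a past of weight one sweeps out a germ of submanifold, its {\em leaf}. A {\em plane} is the sum of a line of $TM$ and a real line transverse to $TM$. A {\em field} is a continuous vector field $Y$ with $dt(Y)=1$. A {\em lift} of $Y$ is a field $\tilde Y$ with $DF\cdot\tilde Y=Y\circ F$. Lifts are unique, because regular points are dense, and they always exist near regular points.

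\subsection{An invariant plane field}

\begin{lemma}\label{plane}
There is a bounded continuous plane field $\Pi$ on $N$, with $\Pi\cap TM$ in the cone, such that:
\begin{enumerate}
\item $DF\cdot\Pi_x=\Pi_{F(x)}$ whenever $x$ and $F(x)$ lie in $N$;
\item $\Pi$ is smooth outside $\A$;
\item at each point that has a past, $\Pi$ is tangent to its leaf.
\end{enumerate}
\end{lemma}

\begin{proof}
Write planes as graphs $v_2=av_1+b\,dt$ with $|a|\le1$, and take convex combinations in the coordinates $(a,b)$. Let $D_{ij}$ be the blocks of $Df_t$, and let $\partial_tf_t=(e_1,e_2)$. The action of $DF$ is
$$a'=(D_{21}+D_{22}a)(D_{11}+D_{12}a)^{-1},\qquad b'=D_{22}b+e_2-a'(D_{12}b+e_1).$$
This is a contraction in $a$ and, for given $a$, an affine contraction in $b$.

By Lemma \ref{open}(2) and the limit principle, $P$ is a closed submanifold of $N_0\setminus\A$. Using a partition of unity, choose a smooth plane field $\Pi^0$ on $N_0\setminus\A$ that is tangent to $P$ and has $|a|\le1$.

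Let $\chi:N'\to[0,1]$ be smooth, equal to $1$ on $F(\bar U)\cap N'$, and supported in the open set $F(N')$. The closure of $\{\chi<1\}$ is a compact subset of $N_0\setminus\A$. By contraction, first in $a$ and then in $b$, the equation
$$\Pi=\chi\,F_*\Pi+(1-\chi)\,\Pi^0$$
has a bounded continuous solution on $N'$. It satisfies (1).

Near a point outside $\A$, the preorbits in $N'$ have bounded length. So finitely many substitutions express $\Pi$ in terms of $\Pi^0$ and $\chi$, and this gives (2).

For finite pasts, (3) follows by induction on the length. Indeed, if $\chi(x)>0$, the past of $x$ goes through its preimage in $N'$, by Lemma \ref{open}(1). Along an infinite past $\chi=1$, and (3) follows by contraction.
\end{proof}

We will often use the following observation. In fold coordinates, a field $Y$ with $|dw(Y)|\le c|w|$ has the lift
\begin{equation}\label{lift}
\tilde Y^u=Y^u\circ F,\qquad \tilde Y^v=\frac{Y^w\circ F}{2v},
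\end{equation}
which is continuous because $|\tilde Y^v|\le c|v|/2$.

\begin{lemma}\label{liftN}
A field tangent to $\Pi$ on an open subset of $N$ has lifts under all the iterates of $F$. These lifts are tangent to $\Pi$ in $N$.
\end{lemma}

\begin{proof}
Suppose that $x$ is critical and $y=F^n(x)$ lies in the domain of the field. This orbit segment is the only past of $y$. So $x$ is a fold, $F^{n-1}$ is regular at $F(x)$, and $y\notin\A$. Near $y$, the plane field $\Pi$ is smooth and tangent to the leaf. Hence $|dw(Y)|\le c|w|$ near $F(x)$, and \eqref{lift} applies. The last assertion follows from invariance, since an orbit segment with both ends in $N$ is contained in $N$.
\end{proof}

\subsection{Construction on the basins of the sinks}

Let $Q^*$ be $Q$ with the sinks removed. Below, Lipschitz means locally Lipschitz in the space variable, uniformly in $t$. A field $Y$ on an open subset of $Q^*$ is {\em admissible} if:
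\begin{itemize}
\item[(a)] It has lifts under all the iterates of $F$. They are tangent to $\Pi$ near each point of $\A\cap N$ in their domains.
\item[(b)] $Y$ is Lipschitz outside $\A$.
\item[(c)] Near a point with exactly one infinite past, which contains no critical point, $Y$ is Lipschitz on the leaf of this past.
\item[(d)] In the real case, near a point with an infinite past through a fold, $|dw(Y)|\le c|w|$ on the side $w<0$. Here the fold coordinate $w$ is carried forward along the past.
\end{itemize}

\begin{lemma}\label{local}
Every $y\in Q^*$ has a neighborhood that carries an admissible field.
\end{lemma}

\begin{proof}
By the limit principle, every past of a point near $y$ is close to a past of $y$. So lifts and tangencies need only be checked along the pasts of $y$. By Lemma \ref{open}(3) there are three cases.

{\em Case 1: $y$ has no past, or a single one that starts at a cusp.} If there is no past, take $Y=\partial_t$. Otherwise take $\partial_t$ in the normal coordinates of the family of cusps, and carry it forward to $y$. This field is smooth and has smooth lifts. No point near $y$ lies in $\A$.

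For the other cases we attach a germ of plane field $\Pi_\alpha$ to each past $\alpha$ of weight one that has no critical point between its beginning and its end. If $\alpha$ is finite, $\Pi_\alpha$ is the image of $\ker dw$, where $w$ is the coordinate of the initial fold. If $\alpha$ is infinite, $\Pi_\alpha$ is the image of $\Pi$ from a remote point of $\alpha$ in $N$.

By \eqref{lift} or Lemma \ref{liftN}, a field tangent to $\Pi_\alpha$ satisfies (a) along $\alpha$. The plane field $\Pi_\alpha$ is smooth, except at the points that have an infinite past close to $\alpha$. On the leaf of such a past it is the tangent plane, so its restriction to that leaf is smooth.

{\em Case 2: $y$ has one past $\alpha$ of weight one, or two pasts $\alpha,\beta$ that are not nested.} If there is only one, let $\Pi_\beta$ be any smooth plane field whose line is transverse to that of $\Pi_\alpha$. By (T2) there is a unique field $Y$ tangent to $\Pi_\alpha\cap\Pi_\beta$. It satisfies (a) and (b). At a point with exactly one infinite past, one of the two plane fields is smooth and the other is tangent to the leaf, which gives (c). Condition (d) is void.

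{\em Case 3: $y$ has two nested pasts.} Then $y=F^n(x)$, where $x$ is a fold with a past $\alpha$, and $F^{n-1}$ is regular at $F(x)$. It is enough to define $Y$ near $F(x)$. By (T3) there is a unique field $\tilde Y$ near $x$ tangent to
$$\Pi_\alpha\cap\iota_*\Pi_\alpha .$$
It is invariant under $\iota$. So $\tilde Y^u$ and $2v\tilde Y^v$ are even in $v$, and they define continuous functions $Y^u$ and $Y^w$ of $(t,u,w)$, with $Y^w=0$ on $w=0$. The field $Y$ has the lift $\tilde Y$, so it satisfies (a).

The field $\tilde Y$ is smooth outside $\A\cup\iota\A$. A smooth even function of $v$ is a Lipschitz function of $v^2$, over $\mathbb R$ or $\mathbb C$. This gives (b), and (c) follows as in Case 2.

In the real case $Y$ is so far defined only for $w\ge0$. For $w<0$ put
$$Y^w=0,\qquad Y^u(t,u,w)=\frac1{2|w|}\int_{u-|w|}^{u+|w|}Y^u(t,s,0)\,ds .$$
This extension is continuous. It is Lipschitz for $w<0$, and near the points of $\{w=0\}\setminus\A$. It satisfies (d).
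\end{proof}

Admissibility is preserved by convex combinations with smooth coefficients. By Lemma \ref{open}(1) it is also preserved by the action of $F$ in $Q^*$. The orbit space $Q^*/F$ is a compact manifold fibered over $I$. A partition of unity on it therefore gives an $F$-invariant admissible field $X$ on $Q^*$.

Along a sink $p_t$ define $X$ as the velocity of $(t,p_t)$. Let $Z$ be the difference between $X$ and this velocity in local charts. Invariance gives $Z(Fx)=Df_t\cdot Z(x)+O(|x-p_t|)$. Since $Df_t$ is a contraction, $Z$ tends to zero at the sinks. So $X$ is continuous on $Q$.

By (a), and because sinks have no finite pasts, $X$ lifts to an invariant field on all of $B$.

\subsection{Extension to the whole manifold}

On $N$, a field tangent to $\Pi$ is determined by its component $X_1\in E_1$. Invariance then reads
$$X_1(Fx)=R(x)X_1(x)+e(x),\qquad R=D_{11}+D_{12}a,\quad e=D_{12}b+e_1 .$$
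Here $R$ is uniformly expanding, and $e$ is bounded and continuous. Let $R_j(x)=R(F^{j-1}x)\cdots R(x)$. Along an orbit segment in $N$,
\begin{equation}\label{series}
X_1(x)=-\sum_{j=0}^{n-1}R_{j+1}(x)^{-1}e(F^jx)+R_n(x)^{-1}X_1(F^nx).
\end{equation}
On $S\cap N$, define $X$ as the vector of $\Pi$ whose component $X_1$ is the infinite series. This is continuous and invariant on $S\cap N$.

We check that it fits continuously with the field on $B$. Let $x_k\in B$ tend to $x\in S\cap N$. Let $y_k=F^{n_k}(x_k)$ be the next to last point of the orbit of $x_k$ in $N$. Then $n_k\to\infty$, and every limit point of $(y_k)$ lies in $\A\cap N\cap B$. By (a), for large $k$ the vectors $X(y_k)$ are bounded and tangent to $\Pi$. By invariance $X$ is tangent to $\Pi$ along the whole segment from $x_k$ to $y_k$. So \eqref{series} with $n=n_k$ gives $X(x_k)\to X(x)$.

Thus $X$ is continuous on $N$, and tangent to $\Pi$ on a neighborhood of $S\cap N$. By Lemma \ref{liftN} and the uniqueness of lifts, it extends to an invariant field on the open set $B\cup S$.

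Near $K$, formula \eqref{series} holds for the whole space component of $X$, with $R=Df_t$ and $e=\partial_tf_t$. Define $X$ on $K$ by the infinite series. An orbit that starts close to $K$, but not in $K$, stays for a long time in a fixed expanding neighborhood of $K$. It then reaches the complement of this neighborhood, where $X$ is bounded. So $X$ is continuous at $K$ too.

We have obtained a field $X$ on $I\times M$ with $DF\cdot X=X\circ F$.

\subsection{Construction of the conjugacy}

Integral curves of $X$ exist by Peano's theorem, and $F$ maps integral curves to integral curves. Say that a point is {\em good} if the germ of integral curve through it is unique.

\begin{lemma}\label{back}
If $F(x)$ is good, then $x$ is good.
\end{lemma}

\begin{proof}
This is clear at a regular point. At a fold, $2vX^v=X^w\circ F$ is even in $v$. So $X^v$ is odd, and $X$ is tangent to $C$. Hence some integral curve through $x$ lies in $C$. Any other has the same image. A fold value has only one preimage near $x$, so the two curves coincide.

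At a cusp it is enough to show, in the same way, that the curve $u=v=0$ is an integral curve. Tangency to $C=\{3v^2+u=0\}$ at the nearby folds gives $X^u=0$ on this curve. Invariance reads $X^w\circ F=(3v^2+u)X^v+vX^u$, and $X^u$ is constant on the fibers of $F$. Apply this to the three points with $u=-r^2$ and $v=0,\pm r$, which have the same image. We find that the three values of $X^v$ add up to zero. Letting $r\to0$ gives $X^v=0$ at the cusp.
\end{proof}

\begin{lemma}\label{unique}
Every point is good.
\end{lemma}

\begin{proof}
By Lemma \ref{back}, it is enough to consider the points of $K$, the points of $S$ whose forward orbit is very close to $\Lambda$, and the points of $Q$. Let $\gamma$ be an integral curve through such a point $x$, with $\gamma(t_0)=x$.

Since $X$ is bounded, all the curves $F^n\gamma$ have uniformly bounded speed. So for $t$ near $t_0$, the forward orbit of $\gamma(t)$ stays uniformly close to that of $x$. The same holds for the lifts of $\gamma$ along an infinite past without critical points, because the inverse branches near $\Lambda$ and near the sinks are defined on balls of a fixed radius. This has two consequences. The sinks are good. And

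\noindent$(**)$ an integral curve through a point stays in the leaf of each infinite past of weight one of that point that contains no critical point.

If $x\in K$, uniqueness follows from expansivity.

If $x\in S$, then $\gamma$ lies in the smooth submanifold $\Sigma$ swept out by the continuation of the local stable curve of $x$. If $x\in\A$, then by $(**)$ it lies in the transverse intersection of $\Sigma$ with a leaf, which is a single curve. If $x\notin\A$, then $\gamma$ is tangent to the smooth line field $\Pi\cap T\Sigma$. In both cases it is unique.

Let $x\in Q^*$. If $x\notin\A$, use (b). If $x$ has two infinite pasts, then by $(**)$ and (T2) the curve $\gamma$ is the intersection of their leaves. If it has just one, without critical points, use $(**)$ and (c).

It remains to treat an infinite past through a fold $c$. Pulling back by regular iterates, we may assume $x=F(c)$. In the real case, (d) and Gronwall's inequality show that $\gamma$ stays in $w\geq0$. So in both cases $\gamma$ has a continuous lift $\tilde\gamma$ through $c$, given by a choice of $v(t)=\sqrt{w(t)}$ on each interval where $w\neq0$.

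On these intervals $\tilde\gamma$ is an integral curve. Since $X^v$ is continuous and vanishes on $C$, the function $v(t)$ has derivative zero at its zeros. So $\tilde\gamma$ is an integral curve everywhere, and so is $\iota\tilde\gamma$. By $(**)$ both lie in the leaf $\mathcal L$ of the past of $c$. Thus $\tilde\gamma\subset\mathcal L\cap\iota\mathcal L$, which is a single curve by (T3).
\end{proof}

A continuous field with unique integral curves has a continuous flow. So $X$ defines homeomorphisms $h_t$ of $M$, such that $t\mapsto(t,h_t(x))$ is the integral curve through $(0,x)$. Its image under $F$ is the integral curve through $(0,f(x))$. That is,
$$f_t\circ h_t=h_t\circ f .$$
Hence $f_1$ is conjugate to $f$. This completes the proof of Theorem \ref{real}. Together with Proposition \ref{ex}, it also proves Theorem \ref{complex}.

\section{Questions}

The proof of necessity uses perturbations with small support, which do not exist for holomorphic maps.

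\noindent{\bf Question 1:} Does every structurally stable Axiom A endomorphism of $\PP^2$ satisfy the Strong Transversality Condition?

The construction of Section 4 makes sense in $\PP^k$. For large $k$, however, generic maps have critical points whose local degree exceeds the dimension. Too many unstable hypersurfaces may then be forced to meet.

\noindent{\bf Question 2:} For which $k\geq3$ does $\PP^k$ carry a structurally stable endomorphism of degree at least two?

\end{document}
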